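\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\pD}{{}^pD}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Betti numbers of theta intersections on arbitrary Jacobians}
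\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H40, 14H51, 14F20, 11G20}

\begin{abstract}
Shende and Tsimerman conjectured, and Sawin proved, that intersections of theta loci in hyperelliptic Jacobians have Betti numbers at most exponential in the genus. We settle the corresponding problem for arbitrary curves in arbitrary characteristic. An exponential bound holds for all curves and all translates if the theta loci carry their intersection complexes, and it fails for ordinary cohomology. As consequences, we bound the Betti numbers of the Brill--Noether varieties of every curve, and we prove a decorrelation theorem for line bundles on curves of large genus over a fixed finite field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tablecontents

\section{Introduction}

\subsection{Background}

Let $C$ be a smooth projective curve of genus $g\geq2$ over an algebraically closed field, and let $J$ be its Jacobian. For $0\leq d\leq g$, the Abel--Jacobi map $u\colon C_d\to J$ sends the $d$-th symmetric product birationally onto the \emph{theta locus} $W_d$. Over a finite field, correlations between line bundles on $C$ are point counts on intersections of translates of these loci. To estimate such counts when the field is fixed and $g$ grows, one needs the Betti numbers of the intersections to be at most exponential in $g$. General estimates such as those of \cite{Katz,QST} are too weak for this, because the theta divisor has self-intersection $g!$.

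Shende and Tsimerman met this problem in their work on the function field version of the mixing conjecture of Michel and Venkatesh. For \emph{hyperelliptic} curves, they conjectured an exponential bound for the intersection of two translates, and they proved it in characteristic zero \cite[Conjecture 1.4 and Theorem 1.5]{ST}. Sawin, in a paper with an appendix by Tsimerman, proved the conjecture in positive characteristic with a bound of order $28^g$ \cite{Sawin}. Both proofs compare Betti numbers with polar multiplicities, which are then estimated using the explicit geometry of special divisors on a hyperelliptic curve.

On a hyperelliptic curve, $W_d$ is a rational homology manifold (see \cite[Lemma 3.1]{ST}), so its intersection complex $\IC_{W_d}$ is a shifted constant sheaf. This is no longer true for other curves, and the problem splits into two versions, one for each choice of coefficients. To our knowledge, neither version has been settled.

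\subsection{Our contribution}

Our main goal is to prove the version with intersection complexes for every curve. We write $b(X)$ for the sum of the $\ell$-adic Betti numbers of a projective variety $X$. Given $n\geq2$, degrees $0\leq d_1,\dots,d_n\leq g$, signs $\eps_i=\pm1$, and points $x_i\in J$, consider the \emph{theta intersection}
\begin{equation}\label{eq:X}
X=\Big\{(D_1,\dots,D_n)\in\prod_{i=1}^nC_{d_i}\ \Big|\ \eps_1u(D_1)+x_1=\dots=\eps_nu(D_n)+x_n\Big\}.
\end{equation}
We make no genericity assumption, so $X$ may be singular and may have components of excess dimension.

\begin{introthm}[= Theorem \ref{thm:main}]\label{A}
For every curve $C$, in any characteristic, and for all choices of $d_i,\eps_i,x_i$, we have
\[
b(X)\leq 2^n(g+1)^{2n}\big((2n+2)\,16^{n-1}\big)^g.
\]
For $n=2$ the bound is $4(g+1)^4\,96^g$.
\end{introthm}

Denote this bound by $B_n(g)$.

\begin{introcor}[= Corollaries \ref{cor:IC} and \ref{cor:BN}]\label{B}
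For every curve $C$ the following hold.
\begin{enumerate}
\item[(a)] The cohomology $H^*\big(J,\bigotimes_{i=1}^n\IC_{\eps_iW_{d_i}+x_i}\big)$ has dimension at most $B_n(g)$.
\item[(b)] For $r\geq1$ and $d\leq g$, the variety of linear series $G^r_d(C)$ satisfies $b(G^r_d(C))\leq B_{r+1}(g)$.
\end{enumerate}
\end{introcor}

For hyperelliptic $C$ and $n=2$, part (a) is the theorem of Shende--Tsimerman and Sawin, with a worse constant than Sawin's. The version with constant coefficients is false.

\begin{introthm}[= Theorem \ref{thm:ordinary}]\label{C}
If $C$ is a general curve whose genus $g$ is a square, then $b(W_{g-1})\geq(\sqrt g/3)^g$.
\end{introthm}

Theorem \ref{A} allows us to carry the point counting argument of \cite{ST} over to all curves.

\begin{introthm}[= Corollary \ref{cor:mixing}]\label{D}
Let $C$ be a curve of genus $g$ over $\F_q$, let $x\in J(\F_q)$, and let $s\geq1$. Assume that over $\overline\F_q$ the class $x$ is not a difference of two effective divisors of degree $2s$. Then
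\[
\bigg|\frac1{\#J(\F_q)}\sum_{L\in\Pic^{g-1}(C)(\F_q)}q^{h^0(L)+h^0(L+x)}-4\bigg|\leq 6(g+1)^4\,1152^g\,q^{-(s-1)/2}.
\]
\end{introthm}

If $s\geq\eta g$ for a fixed $\eta>0$, and $q$ is fixed and large in terms of $\eta$, then the right side tends to zero exponentially as $g\to\infty$. The mean of $q^{h^0(L)}$ tends to $2$ in this range, so $q^{h^0(L)}$ and $q^{h^0(L+x)}$ become uncorrelated.

The main step in the proof of Theorem \ref{A} is an inequality that applies to any variety over a power of a Jacobian. It bounds every fiber by finitely many generic fibers. For $j\in\{0,\dots,g\}^m$, put $C_j=\prod_iC_{j_i}$, and let $u\colon C_j\to J^m$ be the product of the Abel--Jacobi maps.

\begin{introthm}[= Theorem \ref{thm:fibers}]\label{E}
Let $f\colon Y\to J^m$ be a morphism from a smooth projective variety. Let $F_j$ be the geometric generic fiber of the map $Y\times C_j\to J^m$ given by $(z,D)\mapsto f(z)-u(D)$. Then for every $x\in J^m$ we have
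\[
b(f^{-1}(x))\leq\sum_{j\in\{0,\dots,g\}^m}\binom g{j_1}\cdots\binom g{j_m}\,b(F_j).
\]
\end{introthm}

In our application the $F_j$ are smooth, and their Euler characteristics are obtained from tautological classes by cup products and Pontryagin products. The factorial in the Poincar\'e formula $[W_{g-t}]=\theta^t/t!$ is what keeps these numbers exponential.

\subsection{Further directions}

We do not determine the optimal base of the exponential in Theorem \ref{A}. It is at least $4n$ by Remark \ref{rem:lower}, so for $n=2$ it lies between $8$ and $96$. It would be interesting to know whether it is linear in $n$, and whether $b(W_{g-1})\leq g^{g/2}\exp(O(g))$ holds for all curves. Theorem \ref{D} gives no information when $s\log q$ is small compared with $g$.

\subsection{The structure of this paper}

In \S\S\ref{sec:perverse}--\ref{sec:jacobians} we collect what we need about perverse sheaves and symmetric products. In \S\ref{sec:fibers} we prove Theorem \ref{E}, and in \S\ref{sec:generic} we estimate the generic fibers that it produces for a theta intersection. Theorem \ref{A} and the remaining results are proved in \S\ref{sec:bound}.

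\subsection*{Notation}
Except in \S\ref{subsec:counting}, the ground field $k$ is algebraically closed. We fix a prime $\ell$ invertible in $k$. A \emph{complex} is a bounded constructible complex of $\Ql$-sheaves. A \emph{generic point} of an irreducible variety is a geometric generic point, and choosing one replaces the ground field by the algebraic closure of the function field. Such an extension changes neither cohomology groups nor the simplicity of perverse sheaves.

\section{Perverse sheaves}\label{sec:perverse}

\subsection{Standard results}

The \emph{constituents} of a complex $K$ are the composition factors of $\bigoplus_i\pH^i(K)$, counted with multiplicity. The Grothendieck group of perverse sheaves is free on the simple objects, and we order it coefficientwise. In this group we put
\[
[K]=\sum_i(-1)^i[\pH^i(K)],\qquad |K|=\sum_i[\pH^i(K)].
\]
The first class is additive in distinguished triangles, and the second is subadditive. We will use the following results.

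\begin{enumerate}
\item[(P1)] Let $h$ be a projective morphism, and let $P$ be a semisimple perverse sheaf of geometric origin, such as the shifted constant sheaf on a smooth variety. Then $Rh_*P$ is a direct sum of shifts of simple perverse sheaves of geometric origin, and $\pH^{-i}(Rh_*P)\cong\pH^i(Rh_*P)$. See \cite[\S\S5.4, 6.2]{BBD}; the spreading out argument given there applies over any algebraically closed field.
\item[(P2)] If $h$ is affine, then $Rh_!$ preserves $\pD^{\geq0}$. Restriction to a closed subscheme that is locally defined by $c$ equations sends $\pD^{\geq0}$ to $\pD^{\geq-c}$ \cite[\S4.1]{BBD}. In particular, $\Ql[e]$ is perverse on a local complete intersection of pure dimension $e$.
\item[(P3)] The shifted nearby and vanishing cycle functors $\psi[-1]$ and $\phi[-1]$ preserve perversity \cite[\S4]{Illusie}.
\item[(P4)] Every perverse sheaf $P$ on an abelian variety $A$ satisfies $\chi(A,P)\geq0$.
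\end{enumerate}

Over $\mathbb C$, (P4) is due to Franecki and Kapranov \cite{FK}. Their argument works in any characteristic by the results of Saito. Indeed, reducing a torsion-free perverse lattice of $P$ gives a perverse sheaf with finite coefficients and the same Euler characteristic. Its characteristic cycle is effective, and $\chi$ is the intersection number of this cycle with the zero section of $T^*A$ \cite[Proposition 5.14 and Theorem 7.13]{Saito}. This number is nonnegative because $T^*A$ is trivial.

\subsection{Generic fibers}

Let $T$ be an irreducible variety of dimension $t$ with generic point $\eta$, and let $S$ be any variety. For complexes on $T\times S$, the functor $R\mapsto R_\eta[-t]$ is perverse $t$-exact and commutes with intermediate extension.

\begin{lemma}\label{lem:generic}
If $R$ is a simple perverse sheaf on $T\times S$ with support $Z$, then $R_\eta[-t]$ is semisimple. The support of each of its simple summands is an irreducible component of $Z_\eta$.
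\end{lemma}

\begin{proof}
We may assume that $Z$ dominates $T$, since otherwise $R_\eta=0$. Write $R$ as the intersection complex of an irreducible local system $\mathcal L$ on a smooth dense open subset $U\subseteq Z$. Then $R_\eta[-t]$ is the intersection complex of $\mathcal L|_{U_\eta}$, so it suffices to show that this local system is semisimple.

The fiber $U_{k(T)}$ over the function field is regular and has the same function field as $U$. Hence $\pi_1(U_{k(T)})\to\pi_1(U)$ is surjective. The fundamental group of a connected component of $U_\eta$ is a normal subgroup of $\pi_1(U_{k(T)})$, and the claim follows from Clifford's theorem on restrictions to normal subgroups.
\end{proof}

\section{Symmetric products and Jacobians}\label{sec:jacobians}

\subsection{Abel--Jacobi maps}\label{subsec:AJ}

Fix a point $o\in C$, and put $u(D)=[D-\deg(D)\,o]\in J$. We identify the cotangent spaces of $J$ with $H^0(C,K_C)$. A form annihilates the image of the differential of $u$ at $D$ if and only if it vanishes on the subscheme $D$ \cite[Chapter IV, \S1]{ACGH}. Adding a fixed point $p$ embeds $C_{d-1}$ into $C_d$, and the complement is the affine variety $(C\setminus p)_d$.

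For $0\leq d\leq g$, let $C_d^\circ\subseteq C_d$ be the open subset where $h^0(D)=1$. The map $u$ identifies $C_d^\circ$ with an open subset of $W_d$, whose full preimage in $C_d$ is $C_d^\circ$.

For these $d$ the map $u\colon C_d\to J$ is semismall, so that $Ru_*\Ql[d]$ is perverse. We recall the argument. Let $Z\subseteq\Pic^d(C)$ be an irreducible subvariety on which $h^0=r+1\geq2$. The pairs $(D,D')\in|L|\times|K_C-L|$ with $L\in Z$ form a variety of dimension $\dim Z+r+(g-d+r-1)$. Addition maps it to $|K_C|=\PP^{g-1}$ with finite fibers, so $\dim Z\leq d-2r$.

\subsection{Tautological classes}

Let $\theta$ be the class of the theta divisor and put $w_t=\theta^t/t!$. Let $h\in H^2(C_d)$ be the class of $C_{d-1}$. For $d\leq g$, the formulas of Poincar\'e and Macdonald state that
\begin{equation}\label{eq:PM}
u_*(h^i)=w_{g-d+i},\qquad c(T_{C_d})=(1+h)^{d-g+1}\exp\Big(\frac{-u^*\theta}{1+h}\Big).
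\end{equation}
See \cite[Chapter I, \S5 and Chapter VII, \S5]{ACGH}. Both hold in any characteristic, as one sees by lifting $C$ to characteristic zero. Since the addition map $C_a\times C_{a'}\to C_{a+a'}$ has degree $\binom{a+a'}a$, the Pontryagin product satisfies
\begin{equation}\label{eq:pontryagin}
w_s\star w_t=\binom{2g-s-t}{g-s}\,w_{s+t-g},
\end{equation}
where the right side is zero if $s+t<g$. Translations and $[-1]$ act trivially on all these classes.

\begin{lemma}\label{lem:chern}
Let $0\leq d,d'\leq g$.
\begin{enumerate}
\item[(i)] We have $u_*c(T_{C_d})=\sum_t\gamma_tw_t$ with $|\gamma_t|\leq4^t$.
\item[(ii)] The push-forward of $c(T_{C_d\times C_{d'}})$ under $(D,D')\mapsto\pm u(D)\pm u(D')$ equals $\sum_v\gamma'_vw_v$ with $|\gamma'_v|\leq8^g\,2^v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=g-d$. By \eqref{eq:PM} and the projection formula, $\gamma_t$ is the coefficient of $h^{t-c}$ in
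\[
\sum_l(-1)^l\binom tl\,h^l(1+h)^{1-c-l}=(1+h)^{1-c-t}.
\]
Thus $|\gamma_0|\leq1$, and for $t\geq1$ we have
\begin{equation}\label{eq:gamma}
\gamma_t=(-1)^{t-c}\binom{2t-2}{t-c}.
\end{equation}
This proves (i). The class in (ii) is the Pontryagin product of two classes as in (i). By \eqref{eq:pontryagin},
\[
|\gamma'_v|\leq\sum_{s+t=g+v}4^{s+t}\binom{g-v}{g-s}\leq4^{g+v}\,2^{g-v}=8^g\,2^v.\qedhere
\]
\end{proof}

\section{Special fibers and generic fibers}\label{sec:fibers}

In this section we prove Theorem \ref{E}. We will move a given point of $J^m$ into generic position along $mg$ copies of $C$. At each step we separate the constituents that are supported in the special fiber from those that spread out to the generic fiber. A separation of this kind also underlies the St\"uckrad--Vogel intersection algorithm and Massey's construction of L\^e cycles \cite{Massey}.

\subsection{The mass of a complex}

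\begin{defn}
Let $A$ be an abelian variety, let $S\subseteq A$ be locally closed, and let $M$ be a complex on $S$. The \emph{mass} of $M$ is
\[
\mu(M)=\sum_P\chi(A,\overline P),
\]
where $P$ runs through the constituents of $M$, and $\overline P$ is the intermediate extension of $P$ to $A$.
\end{defn}

All terms of this sum are nonnegative by (P4). Hence the mass is subadditive in distinguished triangles, and it does not increase under restriction to an open subset of $S$. It is unchanged by such a restriction if the open subset meets the support of every constituent. It is also invariant under shifts and under translations of $A$. If $S$ is a point, then $\mu(M)=\dim H^*(M)$.

\begin{lemma}\label{lem:specialization}
Let $V\subseteq C\times A$ be locally closed, and let $R$ be a simple perverse sheaf on $V$ whose support dominates $C$. Let $p\in C(k)$, and let $y$ be a generic point of $C$. Then the restrictions of $R$ to the fibers $V_p$ and $V_y$ satisfy
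\[
\mu(R_p)\leq\mu(R_y).
\]
\end{lemma}

\begin{proof}
Let $\overline R$ be the intermediate extension of $R$ to $C\times A$. It is simple, and its support $Z$ dominates $C$. So it has no nonzero quotient supported on $p\times A$, which means that $\pH^0(\overline R_p)=0$. By (P3), the triangle $\overline R_p\to\psi\overline R\to\phi\overline R$ shows that $\overline R_p[-1]$ is a perverse subsheaf of $\psi\overline R[-1]$. The set $V_p\cap Z_p$ is open in $Z_p$. Using (P4) and the properness of $A$, we obtain
\[
\mu(R_p)\leq\chi(A,\overline R_p[-1])\leq\chi(A,\psi\overline R[-1])=\chi(A,\overline R_y[-1]).
\]
By Lemma \ref{lem:generic}, every constituent of $\overline R_y[-1]$ has an irreducible component of $Z_y$ as its support. All these components meet $V_y$. The right side is therefore equal to $\mu(R_y)$.
\end{proof}

\subsection{Moving along the curve}

Now let $A=J^m$, and let $K$ be a complex on $A$. For $j\in\{0,\dots,g\}^m$ we view $C_j^\circ=\prod_iC_{j_i}^\circ$ as a locally closed subset of $A$ by means of $u$. Writing $t_x$ for the translation by $x\in A$, we define
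\[
a(j,x)=\mu\big((t_x^*K)|_{C_j^\circ}\big).
\]
In particular $a(0,x)=\dim H^*(K_x)$. Let $\iota_i\colon C\to A$ be the Abel--Jacobi map into the $i$-th factor.

\begin{prop}\label{prop:step}
Let $x\in A(k)$, assume that $j_i<g$, and let $j'$ be obtained from $j$ by raising $j_i$ by one. Let $(p,y)$ be a generic point of $C\times C$. Then
\[
a(j,x)\leq a\big(j',\,x-\iota_i(p)\big)+a\big(j,\,x-\iota_i(p)+\iota_i(y)\big).
\]
\end{prop}

\begin{proof}
Let $\sigma\colon C\times C_j\to C_{j'}$ be the map that adds a point to the $i$-th divisor. Consider the open subset
\[
V=\{(z,D)\in C\times C_j^\circ\mid z\notin\supp D_i,\ \sigma(z,D)\in C_{j'}^\circ\}.
\]
The map $\sigma\colon V\to C_{j'}^\circ$ is \'etale. For $D\in C_j^\circ$ we have $h^0(K_C-D_i)=g-j_i>0$. Hence $(z,D)\in V$ for all but finitely many $z$. As $p$ is generic, $V_p$ contains every $k$-point of $C_j^\circ$, so it meets the support of every constituent of $(t_x^*K)|_{C_j^\circ}$.

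From now on we work over the algebraic closure of $k(p)$, over which $y$ is still generic. Put $M=(t_{x-\iota_i(p)}^*K)|_{C_{j'}^\circ}$. The restrictions of $\sigma^*M$ to $V_p$ and $V_y$ are the restrictions of $t_x^*K$ and of $t_{x-\iota_i(p)+\iota_i(y)}^*K$, respectively. Therefore
\begin{equation}\label{eq:split}
a(j,x)=\mu\big((\sigma^*M)_p\big)\leq\sum_R\mu(R_p),
\end{equation}
where $R$ runs through the constituents of $\sigma^*M$. The support of $R$ is irreducible, so it either dominates $C$ or lies in a single fiber. Fibers other than $V_p$ contribute nothing to \eqref{eq:split}.

Consider first those $R$ whose support dominates $C$. Restriction to the generic fiber is exact up to a shift. By Lemma \ref{lem:specialization}, their total contribution is thus at most
\[
\sum_R\mu(R_y)=\mu\big((\sigma^*M)_y\big)\leq a\big(j,x-\iota_i(p)+\iota_i(y)\big).
\]

It remains to consider those $R$ that are supported in $V_p$. Since $\sigma$ is \'etale, the constituents of $\sigma^*M$ are the simple summands of the semisimple perverse sheaves $\sigma^*Q$, where $Q$ runs through the constituents of $M$. The support of each summand of $\sigma^*Q$ dominates the support of $Q$. So if one of them is supported in $V_p$, then $Q$ is supported in the divisor $H=\{D\in C_{j'}^\circ\mid p\in\supp D_i\}$.

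On $V_p$, the map $\sigma$ is the translation by $\iota_i(p)$, and it identifies $V_p$ with an open subset of $H$. Hence $(\sigma^*Q)_p$ is simple for such a $Q$. It is then the only summand of $\sigma^*Q$ supported in $V_p$, and its mass is $\chi(A,\overline Q)$. The total contribution of these summands is at most $\mu(M)=a(j',x-\iota_i(p))$.
\end{proof}

\subsection{The comparison of fibers}

\begin{thm}\label{thm:fibers}
Let $f\colon Y\to J^m$ be a morphism from a smooth projective variety, and let $F_j$ be the geometric generic fiber of $Y\times C_j\to J^m$, $(z,D)\mapsto f(z)-u(D)$. Then for every $x\in J^m$ we have
\[
b(f^{-1}(x))\leq\sum_{j\in\{0,\dots,g\}^m}\binom g{j_1}\cdots\binom g{j_m}\,b(F_j)\leq2^{mg}\max_jb(F_j).
\]
\end{thm}

\begin{proof}
Take $K=Rf_*\Ql$, so that $b(f^{-1}(x))=a(0,x)$. For each $i$ in turn, apply Proposition \ref{prop:step} $g$ times to all terms obtained so far, choosing new generic points each time. This is allowed because $j_i<g$ before each of these $g$ steps. We arrive at $2^{mg}$ terms $a(j,\xi)$, and a given $j$ occurs in $\prod_i\binom g{j_i}$ of them.

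In each term, the $i$-th coordinate of $\xi$ is obtained from that of $x$ by subtracting $g$ generic points of $C$ and adding some others. All these points are independent. As $C^g\to J$ is surjective, $\xi$ is a generic point of $A=J^m$ over the original field. It thus suffices to show that $a(j,\xi)\leq b(F_j)$ for generic $\xi$.

Apply (P1) to the morphism
\[
Y\times C_j\to A\times A,\qquad(z,D)\mapsto\big(f(z)-u(D),\,u(D)\big),
\]
and restrict to $\xi\times A$. Let $\pi\colon F_j\to A$ be the induced map $(z,D)\mapsto u(D)$. By Lemma \ref{lem:generic} we have $R\pi_*\Ql=\bigoplus_\alpha P_\alpha[n_\alpha]$ with simple perverse sheaves $P_\alpha$ supported in $u(C_j)$. By proper base change, the restriction of this complex to the open subset $C_j^\circ\subseteq u(C_j)$ is $(t_\xi^*K)|_{C_j^\circ}$. Hence
\[
a(j,\xi)\leq\sum_\alpha\chi(A,P_\alpha)\leq\sum_\alpha\dim H^*(A,P_\alpha)=b(F_j).\qedhere
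\]
\end{proof}

\section{Generic intersections}\label{sec:generic}

Throughout this section we fix $n\geq2$, signs $\eps_1,\dots,\eps_n$, a tuple $j\in\{0,\dots,g\}^{n-1}$, and a generic point $\xi$ of $J^{n-1}$. For $d\in\{0,\dots,g\}^n$, let $F(d)$ be the fiber over $\xi$ of the map
\begin{equation}\label{eq:map}
\prod_{i=1}^nC_{d_i}\times\prod_{i=1}^{n-1}C_{j_i}\to J^{n-1},\qquad(D,E)\mapsto\big(\eps_iu(D_i)-u(E_i)-\eps_nu(D_n)\big)_{i<n}.
\end{equation}
We first bound the Euler characteristic of $F(d)$ and then pass to its Betti numbers.

\subsection{Euler characteristics}

\begin{prop}\label{prop:euler}
The scheme $F(d)$ is smooth, and
\[
|\chi(F(d))|\leq\big((2n+2)\,8^{n-1}\big)^g.
\]
\end{prop}

\begin{proof}
Suppose that the differential of \eqref{eq:map} is not surjective at a point $(D,E)$ of $F(d)$. Put $E_n=0$ and $\xi_n=0$. Then there are forms $\omega_1,\dots,\omega_n\in H^0(K_C)$, not all zero, such that $\sum_i\omega_i=0$ and $\omega_i$ vanishes on $D_i$ and on $E_i$.

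Let $I=\{i\mid\omega_i\neq0\}$, so that $\#I\geq2$. Up to a common scalar, the tuples $(\omega_i)_{i\in I}$ of nonzero forms with sum zero make up a variety of dimension $(\#I-1)g-1$. Each tuple allows only finitely many choices of $(D_i,E_i)_{i\in I}$. These divisors determine the differences $\xi_i-\xi_{i'}$ for $i,i'\in I$. The differences therefore lie in a proper closed subset of $J^{\#I-1}$ defined over $k$, which contradicts the genericity of $\xi$.

Thus $F(d)$ is the transverse fiber product over $J$ of $C_{d_n}$ and the $n-1$ varieties $C_{d_i}\times C_{j_i}$. Since $T_J$ is trivial, $\chi(F(d))$ is the degree of the cup product of the push-forwards of their total Chern classes. We have $\int_Jw_{v_1}\cdots w_{v_n}=\binom g{v_1,\dots,v_n}$ whenever $\sum_iv_i=g$. Lemma \ref{lem:chern} now gives
\[
|\chi(F(d))|\leq8^{(n-1)g}\sum_{v_1+\dots+v_n=g}\binom g{v_1,\dots,v_n}2^{v_1+\dots+v_{n-1}}4^{v_n}=8^{(n-1)g}(2n+2)^g.\qedhere
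\]
\end{proof}

\subsection{A Lefschetz inequality}

The next lemma is a relative form of the familiar way of bounding Betti numbers by Euler characteristics of successive hyperplane sections (cf.\ \cite{Katz}). For $0\leq c\leq a\leq g$, put $\lambda_{a,c}=4(a-c)$ if $c<a$, and put $\lambda_{a,a}=1$. Then
\begin{equation}\label{eq:weights}
\sum_{c=0}^a\lambda_{a,c}=1+2a(a+1)\leq2(g+1)^2.
\end{equation}
We embed $C_{a-1}$ into $C_a$ by adding $o$.

\begin{lemma}\label{lem:lefschetz}
Let $Z$ be a variety. For $0\leq a\leq g$, let $Q_a$ be a semisimple perverse sheaf of geometric origin on $C_a\times Z$, and assume that $Q_a|_{C_{a-1}\times Z}\cong Q_{a-1}[1]$ for $a\geq1$. Let $K_a$ be the direct image of $Q_a$ on $Z$. Then
\[
|K_a|\leq\sum_{c=0}^a\lambda_{a,c}\,[K_c].
\]
\end{lemma}

\begin{proof}
Put $K_{-1}=0$. Since $C_a\setminus C_{a-1}$ is affine, (P2) shows that the restriction map $\pH^i(K_a)\to\pH^{i+1}(K_{a-1})$ is an isomorphism for $i\leq-2$ and is injective for $i=-1$. Write $\alpha_a=[\pH^0(K_a)]$ and $\beta_a=[\pH^{-1}(K_a)]$. Then $\beta_a\leq\alpha_{a-1}$, and together with (P1) we get
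\begin{align*}
[K_a]&=\alpha_a-2\beta_a+2\beta_{a-1}-2\beta_{a-2}+\cdots,\\
|K_a|&=\alpha_a+2\beta_a+2\beta_{a-1}+2\beta_{a-2}+\cdots\leq\alpha_a+2\sum_{c<a}\alpha_c.
\end{align*}
The first line gives
\[
[K_a]+[K_{a-1}]=\alpha_a+\alpha_{a-1}-2\beta_a\geq\alpha_a-\alpha_{a-1}.
\]
Summing, we find $\alpha_a\leq[K_a]+2\sum_{c<a}[K_c]$. Substituting this into the bound for $|K_a|$ proves the lemma.
\end{proof}

\subsection{Betti numbers}

\begin{prop}\label{prop:generic}
We have
\[
b(F(d))\leq2^n(g+1)^{2n}\big((2n+2)\,8^{n-1}\big)^g.
\]
\end{prop}

\begin{proof}
For $i<n$ and $0\leq a\leq g$, let $K_{i,a}$ be the direct image of $\Ql[a+j_i]$ under the map
\[
C_a\times C_{j_i}\to J,\qquad(D,E)\mapsto\eps_iu(D)-u(E).
\]
This map factors through $(D,E)\mapsto(D,\eps_iu(D)-u(E))\in C_a\times J$, which is semismall by \S\ref{subsec:AJ}. So Lemma \ref{lem:lefschetz} applies with $Z=J$ and yields
\begin{equation}\label{eq:convolution}
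|K_{i,d_i}|\leq\sum_a\lambda_{d_i,a}\,[K_{i,a}].
\end{equation}

Define $\varphi_i\colon C_c\to J$ by $\varphi_i(D)=\xi_i+\eps_nu(D)$. For complexes $M_1,\dots,M_{n-1}$ on $J$ that are defined over $k$, put
\begin{align*}
Q_c(M_1,\dots,M_{n-1})&=\Big(\bigotimes_i\varphi_i^*M_i\Big)[c-(n-1)g],\\
\Lambda(M_1,\dots,M_{n-1})&=\sum_c\lambda_{d_n,c}\,\chi\big(C_c,Q_c(M_1,\dots,M_{n-1})\big).
\end{align*}
The function $\Lambda$ is multilinear in the classes $[M_i]$. By proper base change and the K\"unneth formula, $Q_c(K_{1,a_1},\dots,K_{n-1,a_{n-1}})$ is a shift of the direct image of the constant sheaf on $F(a_1,\dots,a_{n-1},c)$.

Now let each $P_i$ be a constituent of one of the complexes $K_{i,a}$. Then $Q_c(P_1,\dots,P_{n-1})$ is the shifted generic fiber of a simple perverse sheaf on $J^{n-1}\times C_c$. It is therefore perverse and semisimple by Lemma \ref{lem:generic}, and it is of geometric origin. Lemma \ref{lem:lefschetz}, applied with $Z$ a point, gives
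\[
0\leq\dim H^*\big(C_{d_n},Q_{d_n}(P_1,\dots,P_{n-1})\big)\leq\Lambda(P_1,\dots,P_{n-1}).
\]
By (P1), each $K_{i,d_i}$ is a direct sum of shifts of its constituents. Hence
\[
b(F(d))\leq\Lambda\big(|K_{1,d_1}|,\dots,|K_{n-1,d_{n-1}}|\big).
\]
Since $\Lambda$ is nonnegative on all tuples $(P_i)$ as above, we may substitute \eqref{eq:convolution} in each argument. We obtain
\[
b(F(d))\leq\sum_{a_1,\dots,a_n}\lambda_{d_1,a_1}\cdots\lambda_{d_n,a_n}\,|\chi(F(a_1,\dots,a_n))|.
\]
The result follows from \eqref{eq:weights} and Proposition \ref{prop:euler}.
\end{proof}

\section{The Betti bound}\label{sec:bound}

\subsection{The proof of the Betti bound}

\begin{thm}\label{thm:main}
Every theta intersection \eqref{eq:X} satisfies
\[
b(X)\leq B_n(g)=2^n(g+1)^{2n}\big((2n+2)\,16^{n-1}\big)^g.
\]
\end{thm}

\begin{proof}
The variety $X$ is the fiber over $(x_n-x_i)_{i<n}$ of the morphism
\[
f\colon\prod_{i=1}^nC_{d_i}\to J^{n-1},\qquad D\mapsto\big(\eps_iu(D_i)-\eps_nu(D_n)\big)_{i<n}.
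\]
The generic fibers $F_j$ attached to $f$ in Theorem \ref{thm:fibers} are the varieties studied in \S\ref{sec:generic}. So $b(X)$ is at most $2^{(n-1)g}$ times the bound of Proposition \ref{prop:generic}.
\end{proof}

\begin{rem}\label{rem:lower}
Take $d_1=\dots=d_n=g-1$ and generic $x_i$. The proof of Proposition \ref{prop:euler} and formula \eqref{eq:gamma} give
\[
|\chi(X)|=\sum_{\substack{t_1+\dots+t_n=g\\t_i\geq1}}\binom g{t_1,\dots,t_n}\prod_{i=1}^n\binom{2t_i-2}{t_i-1}.
\]
For fixed $n$, this is $(4n)^g$ up to a factor polynomial in $g$. The exponential growth in Theorem \ref{thm:main} is therefore necessary.
\end{rem}

\subsection{Consequences of the Betti bound}

\begin{cor}\label{cor:IC}
We have $\dim H^*\big(J,\bigotimes_{i=1}^n\IC_{\eps_iW_{d_i}+x_i}\big)\leq B_n(g)$.
\end{cor}

\begin{proof}
Since $C_d\to W_d$ is birational, $\IC_{W_d}$ is a direct summand of $Ru_*\Ql[d]$ by (P1). Up to a shift, the cohomology in question is thus a direct summand of $H^*(X)$.
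\end{proof}

The next proof uses the classical description of the cohomology of a Grassmannian as an exterior power of the cohomology of a projective space (cf.\ \cite{ES}).

\begin{cor}\label{cor:BN}
For $r\geq1$ and $d\leq g$ we have $b(G^r_d(C))\leq B_{r+1}(g)$.
\end{cor}

\begin{proof}
Put $n=r+1$, and let $T_m\subseteq(\PP^{m-1})^n$ be the set of $n$-tuples that span $\PP^{m-1}$. We consider the parts of cohomology groups on which the symmetric group $S_n$ acts by the sign character. The sign part of $H^*((\PP^{m-1})^n)$ is $\bigwedge^nH^*(\PP^{m-1})$, which has dimension $\binom mn$. Stratify $(\PP^{m-1})^n$ by the dimension of the span. The strata map to Grassmannians with fibers $T_{m'}$ for $m'\leq m$. By induction on $m$, the sign part of $H_c^*(T_m)$ vanishes for $m<n$ and is one-dimensional for $m=n$.

Let $X$ be the $n$-fold fiber product of $C_d$ over $J$. We stratify it by the dimension of the linear series spanned by $D_1,\dots,D_n$. The strata map to the varieties $G^{m-1}_d(C)$ with fibers $T_m$, so only the stratum with $m=n$ contributes to the sign part of $H^*(X)$. This stratum is a $T_n$-bundle over $G^r_d(C)$ with the connected structure group $\mathrm{GL}_n$. The sign part of its direct image with compact supports is therefore a shifted constant sheaf of rank one. It follows that $b(G^r_d(C))\leq b(X)\leq B_n(g)$.
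\end{proof}

\subsection{Ordinary cohomology of the theta divisor}

We now show that the intersection complexes in Corollary \ref{cor:IC} cannot be replaced by constant sheaves. The alternating sum in the proof goes back to the work of Parusi\'nski and Pragacz on Euler characteristics of degeneracy loci \cite{PP}.

\begin{thm}\label{thm:ordinary}
If $C$ is a general curve of genus $g=s^2$, then
\[
b(W_{g-1})\geq|\chi(W_{g-1})|\geq(\sqrt g/3)^g.
\]
\end{thm}

\begin{proof}
Write $G^r=G^r_{g-1}(C)$. By the Gieseker--Petri theorem \cite{Gieseker}, $G^r$ is smooth of dimension $\rho_r=g-(r+1)^2$, and it is empty if $\rho_r<0$. The locus in $\Pic^{g-1}(C)$ where $h^0=m$ has dimension at most $g-m^2$, and over it $G^r$ is a bundle of Grassmannians $\mathrm{Gr}(r+1,m)$. Since $\sum_{r\geq0}(-1)^r\binom m{r+1}=1$ for $m\geq1$, we get
\[
\chi(W_{g-1})=\sum_{r\geq0}(-1)^r\chi(G^r).
\]
The map $G^r\to\Pic^{g-1}(C)$ is semismall, because
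\[
g-m^2+2(r+1)(m-r-1)=\rho_r-(m-r-1)^2.
\]
Hence $(-1)^{\rho_r}\chi(G^r)\geq0$ by (P4). As $r+\rho_r\equiv g-1\pmod2$, there is no cancellation in the alternating sum.

It follows that $|\chi(W_{g-1})|\geq\#G^{s-1}$. This is the Castelnuovo number $g!/\prod_{1\leq a,a'\leq s}(a+a'-1)$ \cite[Chapter V, \S1]{ACGH}. The $g$ factors of the denominator have arithmetic mean $s$, so their product is at most $s^g$. The inequality $g!\geq(g/3)^g$ finishes the proof.
\end{proof}

\subsection{Counting divisors over finite fields}\label{subsec:counting}

From now on $C$ is a smooth, projective, geometrically connected curve over $\F_q$, and cohomology is taken over $\overline\F_q$. We follow the method of \cite[\S3]{ST}, in which the high-degree cohomology is determined by weak Lefschetz and duality. Theorem \ref{thm:main} controls the remaining degrees.

\begin{thm}\label{thm:count}
Let $0\leq d_1,d_2\leq g$, put $e=d_1+d_2-g$, and let $M$ be a line bundle of degree $d_1+d_2$ on $C$. Let $s\geq1$, and assume that $H^1(M(-E))=0$ for all effective divisors $E$ of degree at most $2s$ over $\overline\F_q$. Then the variety
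\[
X=\{(D_1,D_2)\in C_{d_1}\times C_{d_2}\mid D_1+D_2\in|M|\}
\]
satisfies
\[
\Big|\#X(\F_q)-\frac{q^{d_1+1-g}}{q-1}\,\#C_{d_2}(\F_q)\Big|\leq5(g+1)^4\,96^g\,q^{e-(s-1)/2}.
\]
\end{thm}

\begin{proof}
By Riemann--Roch, the hypothesis implies that $|M|=\PP^e$ and $2s\leq e+1$. The scheme $X$ is finite over $|M|$, and it is locally defined by $g$ equations in $C_{d_1}\times C_{d_2}$. So it is a local complete intersection of pure dimension $e$.

\emph{The singular locus.} Let $(D_1,D_2)$ be a singular point of $X$, and put $G=\gcd(D_1,D_2)$. Some nonzero form vanishes on both $D_1$ and $D_2$, and hence on $D_1+D_2-G$. Thus $H^1(M(-G))\neq0$, and so $\deg G>2s$. In particular $D_1+D_2\geq2E$ for some $E\in C_s$. For each $E\in C_s$ we have $h^0(M(-2E))=e+1-2s$. The singular locus of $X$ therefore has dimension at most $e-s$.

\emph{Low degrees.} Choose an effective divisor $p_1+\dots+p_N$ of large degree that is defined over $\F_q$. For $0\leq\nu\leq N$, let $X_\nu\subseteq C_{d_1+\nu}\times C_{d_2}$ be defined like $X$, with $M(p_1+\dots+p_\nu)$ in place of $M$. Then $X_0=X$, and $X_{\nu-1}$ is the locus in $X_\nu$ where $D_1$ contains $p_\nu$.

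The direct image of $\Ql$ under $X_\nu\to C_{d_1+\nu}$ is the restriction of $\Ql\boxtimes Ru_*\Ql$ from $C_{d_1+\nu}\times J$ to the graph of a morphism, where $u\colon C_{d_2}\to J$. It lies in $\pD^{\geq e+\nu}$ by \S\ref{subsec:AJ} and (P2). Applying (P2) once more, we see that $H_c^i(X_\nu\setminus X_{\nu-1})=0$ for $i<e+\nu$. Hence $H^i(X_N)\to H^i(X)$ is an isomorphism for $i<e$. Since $X_N$ is a projective bundle over $C_{d_2}$, we obtain Frobenius-equivariant isomorphisms
\[
H^i(X)\cong V^i:=\bigoplus_{l\geq0}H^{i-2l}(C_{d_2})(-l)\qquad\text{for }i<e.
\]

\emph{High degrees.} By (P2), there is a surjection of perverse sheaves $\Ql[e]\to\IC_X$. Its kernel is supported on the singular locus, so the cohomology of the kernel vanishes in degrees of absolute value greater than $e-s$. Poincar\'e duality for intersection cohomology now gives
\[
H^{2e-i}(X)\cong(V^i)^\vee(-e)\qquad\text{for }i<s-1.
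\]

\emph{The trace formula.} Let $\mathrm{Fr}$ be the geometric Frobenius. By Poincar\'e duality on $C_{d_2}$, we have
\[
q^e\sum_{i\geq0}(-1)^i\tr(\mathrm{Fr}^{-1}\mid V^i)=\frac{q^{d_1+1-g}}{q-1}\,\#C_{d_2}(\F_q).
\]
The terms with $i<s-1$ are the contribution of the groups $H^{2e-i}(X)$ to $\#X(\F_q)$. As $V^i$ is pure of weight $i$, the other terms have total absolute value at most $2\,b(C_{d_2})\,q^{e-(s-1)/2}$. Here
\[
b(C_{d_2})=\sum_{i\leq d_2}(d_2+1-i)\binom{2g}i\leq(g+1)4^g.
\]
By Deligne's theorem \cite{Deligne}, the cohomology of $X$ in degrees at most $2e-s+1$ contributes at most $b(X)\,q^{e-(s-1)/2}$ in absolute value. Finally, $X$ is a theta intersection with $n=2$, so $b(X)\leq4(g+1)^4\,96^g$ by Theorem \ref{thm:main}. Adding the two errors proves the theorem.
\end{proof}

\begin{cor}\label{cor:mixing}
Let $x\in J(\F_q)$ and $s\geq1$. Assume that over $\overline\F_q$ the class $x$ is not a difference of two effective divisors of degree $2s$. Then
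\[
\bigg|\frac1{\#J(\F_q)}\sum_{L\in\Pic^{g-1}(C)(\F_q)}q^{h^0(L)+h^0(L+x)}-4\bigg|\leq6(g+1)^4\,1152^g\,q^{-(s-1)/2}.
\]
\end{cor}

\begin{proof}
Take $d_1=d_2=g-1$ and $M=K_C-x$. By Serre duality, the hypothesis of Theorem \ref{thm:count} holds, and $h^0(L+x)=h^0(M-L)$. The class $L$ contains $(q^{h^0(L)}-1)/(q-1)$ rational effective divisors. With $N=\#C_{g-1}(\F_q)$, the sum over $L$ is therefore
\[
\#J(\F_q)+2(q-1)N+(q-1)^2\,\#X(\F_q).
\]
By Theorem \ref{thm:count}, it differs from $\#J(\F_q)+3(q-1)N$ by at most $5(g+1)^4\,96^g\,q^{g-(s-1)/2}$.

Let $\sum_{i=0}^{2g}a_iT^i$ be the numerator of the zeta function of $C$. Then
\[
(q-1)N=\sum_{i<g}a_i(q^{g-i}-1),\qquad\#J(\F_q)=\sum_{i=0}^{2g}a_iq^{g-i},
\]
and $|a_i|\leq\binom{2g}iq^{i/2}$ by Weil's theorem. Hence $|(q-1)N-\#J(\F_q)|\leq4^gq^{g/2}$. Since $s\leq g$, the sum over $L$ differs from $4\,\#J(\F_q)$ by at most $6(g+1)^4\,96^g\,q^{g-(s-1)/2}$. It remains to divide by $\#J(\F_q)\geq(\sqrt q-1)^{2g}\geq(q/12)^g$.
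\end{proof}

\end{document}
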